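\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Smooth bumps on collapsing spaces and on $C(K)$]{Smooth bump functions on collapsing spaces and on Banach spaces $C(K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a linear form of the collapsing property, we construct in ZFC an isometric predual of a space $\ell_1(I)$ which has no $C^2$ bump function, although each of its separable subspaces has an equivalent $C^\infty$ norm. Thus the existence of a $C^k$ bump is not separably determined for any $k\geq 2$. We also prove that no such example has the form $C(K)$: for every scattered compact space $K$, the space $C(K)$ has a Lipschitz $C^\infty$ bump function.
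\end{abstract}

\maketitle

\section{Introduction}

An old question about smoothness in Banach spaces is whether it can be recognized from separable subspaces; see \cite{DGZ} for the general theory. For norms the answer is negative, since Haydon \cite{Hay90} found a scattered compact space $K$ such that $C(K)$ has no equivalent G\^ateaux smooth norm. His examples, however, do carry $C^\infty$ bump functions \cite{Hay99}. This leaves the following problem: \emph{if every separable subspace of a Banach space has a $C^k$ bump, must the space have one?} For $k=1$ this is the question of whether every Asplund space has a $C^1$ bump, see \cite{Hay96}, \cite{HH}.

The traditional place to look for a counterexample has been among the spaces $C(K)$ with $K$ scattered, whose separable subspaces all have $C^\infty$ norms. Bumps of class $C^\infty$ were obtained for ordinals \cite{Hay96}, for trees \cite{Hay99}, for $\sigma$-discrete compacta \cite{HH}, and for a tree duplicate \cite{Smith}. For arbitrary scattered $K$ the question was left open even for $k=1$. It is recorded by Smith \cite{Smith}, who also mentions a reported consistent example of a different kind, which we do not use. Brech and Koszmider \cite{BK} note that a Fr\'echet smooth bump was not known to exist for Kunen's compact space or for theirs.

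Our purpose is to solve the problem for all $k\geq 2$, and to solve it within the class of spaces $C(K)$ for all $k\geq 1$. The starting point is the \emph{collapsing property} of Candido \cite{Can}, which develops constructions from \cite{KZ} and \cite{CK}. Assuming $\clubsuit$, Candido builds a scattered space in which uncountable separated families of tuples accumulate according to any prescribed pattern. Two families on which a weak$^*$ continuous function behaves differently can then be made to approach the same point, and this rules out all but a few operators.

We apply this idea to nonlinear functions. Separated tuples are replaced by disjointly supported vectors, and a new point is added so that the sum of these vectors belongs to the space. Only continuum many configurations have to be anticipated, so a counting argument takes the place of $\clubsuit$.

\begin{theorem}\label{main1}
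There is a Banach space $X$ of density at most $\mathfrak c$, with $X^*$ isometric to a space $\ell_1(I)$, such that:
\begin{itemize}
\item[(1)] every closed separable subspace of $X$ has an equivalent $C^\infty$ norm which locally depends on finitely many coordinates;
\item[(2)] $X$ has no bump function with locally uniformly continuous derivative, and in particular no $C^2$ bump function;
\item[(3)] $X$ has no continuous bump function which locally depends on finitely many coordinates.
\end{itemize}
\end{theorem}

Theorem \ref{main1} makes no assertion about $C^1$ bumps. The sums needed in its proof may have ranges that are dense in an interval, which is impossible for continuous functions on a scattered compact space. Our second theorem turns this obstacle to collapsing into a construction of bumps. It also holds in ZFC.

\begin{theorem}\label{main2}
Let $K$ be a scattered compact space and $\epsilon>0$. There is a $(1+\epsilon)$-Lipschitz $C^\infty$ function $u:C(K)\to\mathbb R$, locally depending on finitely many evaluations, such that $|u(f)-\|f\||\leq\epsilon$ for all $f\in C(K)$. In particular, $C(K)$ has a Lipschitz $C^\infty$ bump function which locally depends on finitely many coordinates.
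\end{theorem}

We proceed in the following order. Section \ref{Sec-Prelim} fixes terminology. In Section \ref{Sec-Space} we construct the space $X$ and establish its collapsing property. Section \ref{Sec-Aux} contains two auxiliary results on smooth functions, one for each main theorem. Theorem \ref{main1} is proved in Section \ref{Sec-NoBump} and Theorem \ref{main2} in Section \ref{Sec-CK}. Section \ref{Sec-Geo} collects some consequences.

\section{Terminology and Basic Facts}\label{Sec-Prelim}

Banach spaces are real, compact spaces are Hausdorff, and derivatives are taken in the sense of Fr\'echet. A \emph{bump function} is a nonzero real function with bounded support. A function \emph{locally depends on finitely many coordinates} if each point has a neighborhood on which the function factors through a bounded linear map into some $\mathbb R^n$. For norms, this condition and smoothness are required only away from the origin.

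We write $\mathbf 1_S$ for the indicator of a set $S$, and we fix a $C^\infty$ function $\chi:\mathbb R\to[0,1]$ with
\[\chi=0\ \text{ on }(-\infty,2],\qquad \chi=1\ \text{ on }[3,\infty).\]

Let $K$ be a scattered compact space. Every $f\in C(K)$ has countable range, see \cite[\S 8.5]{Se}. The \emph{rank} of $t\in K$ is the ordinal $\alpha$ with $t\in K^{(\alpha)}\setminus K^{(\alpha+1)}$, and the \emph{height} of $K$ is the least $\alpha$ with $K^{(\alpha)}=\emptyset$. For each $t$ we fix a clopen neighborhood $V_t$ all of whose other points have smaller rank than $t$. For a finite set $A$ we put $V_A=\bigcup_{t\in A}V_t$. Following \cite{HH}, we call $A$ \emph{admissible} if $s\notin V_t$ for all distinct $s,t\in A$. The empty set is admissible. The next fact is \cite[Lemma 2]{HH}.

\begin{lemma}\label{Lem:Admissible}
For each closed $H\subset K$ there is a unique admissible set $A$ with $A\subset H\subset V_A$.
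\end{lemma}
\begin{proof}
Take the finitely many points of maximal rank in $H$, remove their neighborhoods $V_t$ from $H$, and repeat. The ranks decrease, so the process stops and yields $A$. Suppose that $B\neq A$ is another such set. Take $t$ of maximal rank in the symmetric difference, say $t\in A\setminus B$. Then $t\in V_s$ for some $s\in B$ of greater rank. Hence $s\in A$, contrary to admissibility.
\end{proof}

For a compact space $K$, let $\mathcal F(K)$ be the class of functions on $C(K)$ which, near each point, have the form
\begin{equation}\label{Eq:Finite}
f\mapsto G(f(t_1),\ldots,f(t_n)),\qquad t_1,\ldots,t_n\in K,\quad G\in C^\infty(\mathbb R^n).
\end{equation}
A function $M:C(K)\to\mathbb R$ is \emph{approximable} if for every $\epsilon>0$ there is a $(1+\epsilon)$-Lipschitz $u\in\mathcal F(K)$ with $|u-M|\leq\epsilon$ everywhere. A nonempty compact space $K$ has \emph{property} (A) if $f\mapsto\max_Kf$ is approximable. If a closed subspace $H\subset K$ has (A), then $f\mapsto\max_Hf$ is approximable on $C(K)$.

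For $\eta>0$, the function $(s_1,\ldots,s_n)\mapsto\eta\log\sum_ie^{s_i/\eta}$ is smooth, is $1$-Lipschitz for the supremum norm, and differs from $\max_is_i$ by at most $\eta\log n$. Hence the maximum of finitely many approximable functions is approximable. In particular, nonempty finite spaces have (A).

\section{A Collapsing Space in ZFC}\label{Sec-Space}

Let $\varGamma=\omega_1^{\leq\omega}$ be the set of all sequences of countable ordinals of length at most $\omega$. Its finite members are called \emph{nodes}. For a node $\nu$, the \emph{cone} $\varGamma_\nu$ consists of $\nu$ and all its extensions in $\varGamma$. We identify each $\gamma\in\varGamma$ with the indicator of the set of its finite initial segments. This makes $\varGamma$ a closed subset of a Cantor cube. Thus $\varGamma$ is compact and zero-dimensional, and the cones are clopen. The \emph{support} of a function on $\varGamma$ is the set where it is nonzero, and $\|\cdot\|$ is the supremum norm.

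\begin{definition}
A \emph{separated system} is a family $S=\{(\nu_\sigma,h_\sigma):\sigma\in2^{<\omega}\}$ such that, for every $\sigma$,
\begin{itemize}
\item[(1)] $\nu_\sigma$ is a node, and $\nu_{\sigma0}$, $\nu_{\sigma1}$ are incomparable extensions of $\nu_\sigma$;
\item[(2)] $h_\sigma:\varGamma\to[-1,1]$ has countable support, contained in $\varGamma_{\nu_\sigma}\setminus(\varGamma_{\nu_{\sigma0}}\cup\varGamma_{\nu_{\sigma1}})$.
\end{itemize}
\end{definition}

\begin{definition}[Collapsing property]
A linear subspace $E\subset\ell_\infty(\varGamma)$ has the \emph{collapsing property} if, for every separated system with all $h_\sigma\in E$, there are $\xi\in2^\omega$ and $u\in E$ such that, for each $n<\omega$, the function $u-\sum_{i<n}h_{\xi|i}$ is supported in $\varGamma_{\nu_{\xi|n}}$ and has norm $\sup_{i\geq n}\|h_{\xi|i}\|$.
\end{definition}

The choice of branches in the next proof is the familiar diagonalization behind Bernstein sets and Shelah's black box.

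\begin{theorem}\label{Thm:Space}
There is a linear subspace $E\subset\ell_\infty(\varGamma)$ with the collapsing property such that:
\begin{itemize}
\item[(1)] $\mathbf 1_{\{\nu\}}\in E$ for every node $\nu$;
\item[(2)] every $x\in E$ has countable support, and $|x|$ is upper semicontinuous;
\item[(3)] every finite subset of $E$ lies in the span of finitely many disjointly supported members of $E$.
\end{itemize}
\end{theorem}
\begin{proof}
Since $|\varGamma|=\mathfrak c$, there are $\mathfrak c$ separated systems. For each of them, the points $\bigcup_n\nu_{\xi|n}$, $\xi\in2^\omega$, are $\mathfrak c$ distinct infinite sequences. By a recursion of length $\mathfrak c$, choose one $\xi=\xi_S$ for each system $S$ so that the resulting points $\beta_S=\bigcup_n\nu_{\xi|n}$ are pairwise distinct.

We attach a function $u_\gamma$ to each $\gamma\in\varGamma$. If $\gamma$ is a node, let $u_\gamma=\mathbf 1_{\{\gamma\}}$. If $\gamma=\beta_S$ and $\xi=\xi_S$, let
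\[u_\gamma=\sum_{n<\omega}h_{\xi|n}+\Big(\limsup_{n\to\infty}\|h_{\xi|n}\|\Big)\mathbf 1_{\{\gamma\}},\]
a pointwise sum of disjointly supported functions. In all other cases let $u_\gamma=0$. Each $u_\gamma$ is bounded and countably supported. Moreover, $|u_\gamma|$ is upper semicontinuous at $\gamma$. Indeed, for $\gamma=\beta_S$ its supremum on the neighborhood $\varGamma_{\nu_{\xi|n}}$ is $\sup_{i\geq n}\|h_{\xi|i}\|$, which tends to $u_\gamma(\gamma)$.

Let $E$ be the linear space of all $x:\varGamma\to\mathbb R$ such that every $\gamma\in\varGamma$ has a neighborhood on which $x$ is a scalar multiple of $u_\gamma$. By compactness, members of $E$ are bounded and countably supported. Conditions (1) and (2) follow.

The space $E$ is stable under multiplication by indicators of clopen sets. Given $x_1,\ldots,x_m\in E$, compactness provides a finite clopen partition of $\varGamma$ such that, for each piece $U$, the functions $x_1\mathbf 1_U,\ldots,x_m\mathbf 1_U$ span a space of dimension at most one. This proves (3).

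Finally, let $S$ be a separated system with all $h_\sigma\in E$, and put $\xi=\xi_S$ and $u=u_{\beta_S}$. Every $\gamma\neq\beta_S$ lies in one of the open sets $\varGamma\setminus\varGamma_{\nu_{\xi|n}}$. On that set $u$ agrees with $\sum_{i<n}h_{\xi|i}\in E$. At $\beta_S$ the defining condition of $E$ is trivial. Hence $u\in E$, and $\xi$, $u$ witness the collapsing property.
\end{proof}

From now on, $E$ is this space and $X$ is its closure in $\ell_\infty(\varGamma)$.

\begin{proposition}\label{Prop:Separable}
Every closed separable subspace of $X$ has an equivalent $C^\infty$ norm which locally depends on finitely many coordinates. Moreover, $|X|\leq\mathfrak c$ and $X^*$ is isometric to a space $\ell_1(I)$.
\end{proposition}
\begin{proof}
Condition (2) of Theorem \ref{Thm:Space} passes to uniform limits. Thus each $x\in X$ has countable support and attains its norm at a point of $\varGamma$. In particular, $|X|\leq\mathfrak c$.

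A closed separable subspace $Y\subset X$ is supported on a countable set $D$. The evaluations at points of $D$, together with their negatives, form a countable James boundary of $Y$: every $y\in Y$ attains its norm at one of them. By a theorem of H\'ajek \cite{Haj95}, a separable Banach space with a countable James boundary has an equivalent $C^\infty$ norm which locally depends on finitely many coordinates. In particular $Y^*$ is separable, so $X$ is an Asplund space.

By Theorem \ref{Thm:Space}(3), $X$ is the closure of a directed union of subspaces isometric to spaces $\ell_\infty^n$. The dual of such a space is isometric to an $L_1$-space \cite{LL}. Since $X^*$ has the Radon--Nikod\'ym property, it is isometric to some $\ell_1(I)$.
\end{proof}

\section{Auxiliary results on smooth functions}\label{Sec-Aux}

We first isolate the only consequence of smoothness that is needed for Theorem \ref{main1}.

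\begin{definition}\label{Def:Flat}
A function $\varphi:X\to\mathbb R$ is \emph{locally flat} if for every $z\in X$ there is $r>0$ with the following property. Whenever $\|y-z\|\leq r$ and $\{d_i\}_i$ is a sequence of disjointly supported vectors of $X$ with $\|d_i\|\leq r$, we have $\varphi(y+d_i)\to\varphi(y)$.
\end{definition}

The first case of the next lemma is essentially due to H\'ajek \cite{Haj98}, and the use of shrinking blocks of coordinates goes back to Wells \cite{Wells}. We include a proof.

\begin{lemma}\label{Lem:Flat}
A function $\varphi:X\to\mathbb R$ is locally flat if it has a locally uniformly continuous derivative, or if it is continuous and locally depends on finitely many coordinates.
\end{lemma}
\begin{proof}
Suppose that $\varphi'$ is uniformly continuous on the open ball $B(z,3r)$, where $r\leq1$. On this ball $\varphi'$ has a modulus of continuity $\varpi$ and is bounded by some $L$. Let $y$ and $\{d_i\}_i$ be as in Definition \ref{Def:Flat}. If the conclusion fails, we may pass to a subsequence and change the sign of $\varphi$ so that $\varphi(y+d_i)-\varphi(y)\geq\epsilon>0$ for all $i$.

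Fix $m\geq2$ and put $n=m^m$. For $t$ in a neighborhood of $[0,1]^n\subset\ell_\infty^n$, let $F(t)$ be the average of $\varphi(y+\sum_{i=1}^nt_{\pi(i)}d_i)$ over all permutations $\pi$. Then $F$ is symmetric, $F'$ is bounded by $L$ and has modulus $\varpi$, and $F(e_1)-F(0)\geq\epsilon$.

Put $S_k=\{1,\ldots,m^{m-k}\}$ for $0\leq k\leq m$. Start at $0$ and add $\frac1m\mathbf 1_{S_k}$ successively for $k=1,\ldots,m$. Before the $k$-th step the current point is constant on $S_{k-1}$, so the partial derivatives of $F$ indexed by $S_{k-1}$ are equal there. The step involves at most a fraction $1/m$ of these coordinates. It therefore changes $F$ by at most $(L/m+\varpi(1/m))/m$.

The same estimate holds if we start at $e_1$ and use the sets $S_k\setminus\{1\}$. Both paths end at the same point. Hence $\epsilon\leq2(L/m+\varpi(1/m))$, which is false for large $m$.

In the second case, $\varphi=G\circ T$ on some ball $B(z,3r)$, where $T$ is a bounded linear surjection onto a finite-dimensional space. Since $T$ is open, $G$ is continuous on the image of this ball. A bounded disjointly supported sequence in $X$ is weakly null, so $Td_i\to0$ and the conclusion follows.
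\end{proof}

The second lemma gives a smooth test for the size of a function, which is reliable as long as the range of the function has a gap. Detecting jumps along a well-ordering is an idea of Talagrand \cite{Tal}.

\begin{lemma}\label{Lem:Test}
For every $\delta>0$ there is a constant $C(\delta)$ with the following property. Let $K$ be a compact space of infinite density $\kappa$ whose nonempty closed subspaces of density less than $\kappa$ have \textup{(A)}. Let $F\subset K$ be nonempty and clopen, and let $0<b-a\leq1$. Then there is a $C(\delta)$-Lipschitz $W\in\mathcal F(K)$, with values in $[0,1]$, such that:
\begin{itemize}
\item[(1)] $W(g)=1$ if $\max_Fg\leq a$;
\item[(2)] $W(g)=0$ if $\max_Fg\geq b$ and $g[K]$ misses a closed subinterval of $[a,b]$ of length $\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\{t_i:i<\kappa\}$ be dense in $F$, with repetitions allowed. By hypothesis, each function
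\[M_i(g)=\sup\big(\{a\}\cup\{g(t_j):j<i\}\big),\qquad i<\kappa,\]
is approximable. Choose a $2$-Lipschitz $v_i\in\mathcal F(K)$ with $|v_i-M_i|\leq\delta/4$, and put
\[\rho_i(g)=\chi\Big(\frac{4(g(t_i)-v_i(g))}{\delta}\Big)\,\chi\Big(\frac{4(b-v_i(g))}{\delta}\Big),\qquad W=\prod_{i<\kappa}(1-\rho_i).\]

Fix $g$. If $\rho_i$ does not vanish identically on $B(g,\delta/16)$, then
\[g(t_i)>M_i(g)+\delta/8\quad\text{and}\quad a\leq M_i(g)<b.\]
For two such indices $i<i'$ we have $M_{i'}(g)\geq g(t_i)>M_i(g)+\delta/8$. Hence there are at most $8/\delta+1$ of them. It follows that $W$ is well defined, belongs to $\mathcal F(K)$, and has a Lipschitz constant bounded in terms of $\delta$ alone.

If $\max_Fg\leq a$, then $g(t_i)-v_i(g)\leq\delta/4$ for all $i$, and so $W(g)=1$. Now suppose that $\max_Fg\geq b$ and that $g[K]$ misses $[s,s+\delta]\subset[a,b]$. Then $\max_Fg>s+\delta$, so there is a least $i$ with $g(t_i)>s+\delta$. For this index $M_i(g)\leq s$. Thus $\rho_i(g)=1$ and $W(g)=0$.
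\end{proof}

\section{Bump functions on the collapsing space}\label{Sec-NoBump}

Throughout this section we fix a function $\varphi:X\to\mathbb R$. By bisection we will find scales $a<b$, as close together as we wish, such that $\varphi$ can be held almost constant under perturbations of size $a$ but not under perturbations of size $b$. The collapsing property will then bring the two behaviors together near one point. Stabilizing a quantity by moving up a tree is also the method of \cite{Hay90}.

A \emph{position} is a pair $p=(x,\nu)$, where $x\in E$ and $\nu$ is a node. We write $\varphi(p)=\varphi(x)$. For $s\geq0$, an \emph{$s$-extension} of $p$ is a position $(x+h,\mu)$ such that $\mu$ extends $\nu$, $\|h\|\leq s$, and $h$ is supported in $\varGamma_\nu\setminus\varGamma_\mu$. This relation is reflexive, and it is transitive because successive increments have disjoint supports.

\begin{remark}\label{Rem:Fresh}
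If $h\in E$ is supported in $\varGamma_\nu$ and $\|h\|\leq s$, then $(x+h,\mu)$ is an $s$-extension of $(x,\nu)$ for some $\mu$. Indeed, $h$ has countable support, whereas the immediate successors of $\nu$ determine uncountably many disjoint cones.
\end{remark}

\begin{definition}
A position $p$ is \emph{$s$-tame} if for every $\epsilon>0$ it has an $s$-extension $q$ such that $|\varphi(q')-\varphi(p)|\leq\epsilon$ for all $s$-extensions $q'$ of $q$.

Let $0\leq a<b\leq1$. We say that $p$ is \emph{critical} for $[a,b]$ if $p$ is not $b$-tame and every $b$-extension of $p$ is $a$-tame. We say that $p$ is \emph{prepared} for $[a,b]$, with constants $c\in\mathbb R$ and $\epsilon>0$, if:
\begin{itemize}
\item[(P1)] every $b$-extension of $p$ is $a$-tame;
\item[(P2)] $|\varphi(q)-c|\leq\epsilon$ for every $a$-extension $q$ of $p$;
\item[(P3)] every $b$-extension of $p$ has a $b$-extension $q$ such that $|\varphi(q')-c|\geq2\epsilon$ for all $a$-extensions $q'$ of $q$.
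\end{itemize}
\end{definition}

\begin{lemma}\label{Lem:Bisection}
\begin{itemize}
\item[(1)] If $p$ is prepared for $[a,b]$, then each $a$-extension of $p$ is both prepared and critical for $[a,b]$.
\item[(2)] If $p$ is critical for $[a,b]$, then some $a$-extension of $p$ is prepared for $[a,b]$.
\item[(3)] If $p$ is critical for $[a,b]$, then some $b$-extension of $p$ is prepared for one of the two halves of $[a,b]$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) By transitivity, (P1)--(P3) pass to every $a$-extension $p'$ of $p$. By (P2) and (P3), every $b$-extension of $p'$ has a $b$-extension $q$ with $|\varphi(q)-\varphi(p')|\geq\epsilon$. So $p'$ is not $b$-tame.

(2) Put $c=\varphi(p)$. Since $p$ is not $b$-tame, there is $\epsilon>0$ such that every $b$-extension of $p$ has a $b$-extension $q_0$ with $|\varphi(q_0)-c|>3\epsilon$. Such a $q_0$ is $a$-tame. Hence it has an $a$-extension $q$ all of whose $a$-extensions $q'$ satisfy $|\varphi(q')-c|\geq2\epsilon$. Thus (P1) and (P3) hold for $p$ and for its $a$-extensions. Since $p$ is itself $a$-tame, one of these extensions also satisfies (P2).

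(3) Let $m=(a+b)/2$. If every $b$-extension of $p$ is $m$-tame, then $p$ is critical for $[m,b]$. Otherwise some $b$-extension of $p$ is not $m$-tame, and that extension is critical for $[a,m]$. In either case apply (2).
\end{proof}

\begin{theorem}\label{Thm:Tame}
If $\varphi$ is locally flat, then every position is $1$-tame.
\end{theorem}
\begin{proof}
Suppose that some position is not $1$-tame. Every position is $0$-tame, so this position is critical for $[0,1]$. By Lemma \ref{Lem:Bisection} there is a position $p_0=(x_0,\nu_0)$ prepared for $[a_0,b_0]=[0,1]$. Fix a map $n\mapsto j(n)$ on $\omega$, with $j(n)\leq n$, which takes every value infinitely often.

We construct positions $p_n=(x_n,\nu_n)$, prepared for intervals $[a_n,b_n]$ with constants $c_n$ and $\epsilon_n$. The position $p_{n+1}$ will be a $b_n$-extension of $p_n$, and $[a_{n+1},b_{n+1}]$ will be a half of $[a_n,b_n]$. Writing $\theta_n=a_n/b_n$, we will then have $(1-\theta_n)b_n=2^{-n}$.

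Suppose that $p_0,\ldots,p_n$ have been constructed. Let $j=j(n)$ and
\[y_n=x_j+\theta_j(x_n-x_j).\]
Then $(y_n,\nu_n)$ is a $b_j$-extension of $p_j$. By (P3), it has a $b_j$-extension $(y_n+k_n,\mu_n)$ such that
\begin{equation}\label{Eq:Far}
|\varphi(q)-c_j|\geq2\epsilon_j\quad\text{for all $a_j$-extensions $q$ of }(y_n+k_n,\mu_n).
\end{equation}
Since $\|\theta_jk_n\|\leq a_j\leq a_n$, the position $(x_n+\theta_jk_n,\mu_n)$ is an $a_n$-extension of $p_n$. It is therefore critical for $[a_n,b_n]$, and it has a $b_n$-extension $(x_{n+1},\mu)$ prepared for a half $[a_{n+1},b_{n+1}]$ of this interval. We take $\nu_{n+1}$ to be either $\mu^\frown0$ or $\mu^\frown1$. With both choices, $p_{n+1}$ is prepared for $[a_{n+1},b_{n+1}]$.

Carrying out the construction with both choices at every stage, we obtain a separated system in $E$. Its entries along any branch are the pairs $(\nu_n,x_{n+1}-x_n)$. Take a branch and a vector $u$ given by the collapsing property, and keep the notation above for this branch. Then $z=x_0+u\in E$ satisfies
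\begin{equation}\label{Eq:Tail}
z-x_n\text{ is supported in }\varGamma_{\nu_n}\quad\text{and}\quad\|z-x_n\|\leq b_n\qquad(n<\omega).
\end{equation}

Let $r>0$ witness local flatness at $z$. Fix $j$ with $2^{1-j}\leq r$, and put
\[y=x_j+\theta_j(z-x_j).\]
Then $\|y-z\|\leq2^{-j}\leq r$. By \eqref{Eq:Tail}, Remark \ref{Rem:Fresh} and (P2),
\begin{equation}\label{Eq:Near}
|\varphi(y)-c_j|\leq\epsilon_j.
\end{equation}

For each of the infinitely many $n$ with $j(n)=j$, put $d_n=(1-\theta_j^2)k_n$. These vectors have disjoint supports, since $k_n$ is supported in $\varGamma_{\nu_n}\setminus\varGamma_{\mu_n}$. Also $\|d_n\|\leq2(1-\theta_j)b_j\leq r$. The vector $w_n=z-x_n-\theta_jk_n\in E$ equals $(z-x_n)\mathbf 1_{\varGamma_{\mu_n}}$, so $\|\theta_jw_n\|\leq\theta_jb_n\leq a_j$. We have
\[y+d_n=y_n+\theta_j(\theta_jk_n+w_n)+(1-\theta_j^2)k_n=y_n+k_n+\theta_jw_n.\]
Remark \ref{Rem:Fresh} and \eqref{Eq:Far} give $|\varphi(y+d_n)-c_j|\geq2\epsilon_j$. Together with \eqref{Eq:Near}, this yields $|\varphi(y+d_n)-\varphi(y)|\geq\epsilon_j$ for all these $n$, contrary to the choice of $r$.
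\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Proposition \ref{Prop:Separable} and Lemma \ref{Lem:Flat}, it remains to show that $X$ has no locally flat bump $\varphi$. After translating and rescaling, we may assume that $\varphi(0)=1$ and that $\varphi(x)=0$ whenever $\|x\|\geq1$. Let $(x,\nu)$ be any $1$-extension of the position $(0,\emptyset)$. Then $x(\nu)=0$, and $(x+\mathbf 1_{\{\nu\}},\nu^\frown0)$ is a further $1$-extension at which $\varphi$ vanishes. Thus $(0,\emptyset)$ is not $1$-tame, contradicting Theorem \ref{Thm:Tame}.
\end{proof}

\section{Bump functions on $C(K)$}\label{Sec-CK}

We will prove that every nonempty scattered compact space has property (A), by induction on density and height. To compute $\max_Kf$ smoothly, we look for a set $V_A$ of smaller height outside which $f$ is small. H\'ajek and Haydon \cite{HH} recognize such a set by a product of two factors, one checking that $f$ is large on $A$ and the other that $f$ is small off $V_A$. Their second factor is a bump, which is the object we are trying to build.

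We allow this circular definition and arrange it along a binary tree. Lemma \ref{Lem:Test} and the countability of $f[K]$ will show that only finitely many levels of the tree matter near any given $f$.

\begin{theorem}\label{Thm:Step}
Let $K$ be an infinite scattered compact space with a unique point $\infty$ of maximal rank. Suppose that \textup{(A)} holds for all nonempty closed subspaces of $K$ of smaller density, and for all nonempty clopen subsets of $K$ not containing $\infty$. Then $K$ has \textup{(A)}.
\end{theorem}
\begin{proof}
Fix $0<\epsilon\leq1$. For $f\in C(K)$ write $f^\circ=f-f(\infty)$. The letter $A$ will range over the admissible subsets of $K\setminus\{\infty\}$. We put $F_A=K\setminus V_A$ and note that $\infty\in F_A$. For clopen $F\subset K$ and $r>0$, let
\[M_{F,r}(f)=\max\big(\{f(\infty)+r\}\cup f[F]\big).\]
This function is $1$-Lipschitz, and it is approximable if $\infty\notin F$.

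\smallskip
\noindent\emph{Step 1: the tests.}
Let $I_\sigma=[l_\sigma,r_\sigma]$, $\sigma\in2^{<\omega}$, be the intervals of the middle-thirds construction in $I_\emptyset=[1,2]$, with $I_{\sigma0}$ to the left of $I_{\sigma1}$. Let $m_\sigma$ be the midpoint of $I_\sigma$. Writing $n=|\sigma|$ and $\delta_n=3^{-n-1}/8$, we have
\[r_{\sigma0}=m_\sigma-4\delta_n,\qquad l_{\sigma1}=m_\sigma+4\delta_n.\]
Put $w_\sigma=2^{-k}$, where $k$ is the number of ones in $\sigma$, and $J_\sigma=[r_{\sigma0}-w_\sigma,r_{\sigma0}]$. We say that $f$ has a \emph{gap at $\sigma$} if $f^\circ[K]$ misses a closed subinterval of $J_\sigma$ of length $\delta_n$. This is an open condition on $f$.

Let $W_{\sigma,A}$ be given by Lemma \ref{Lem:Test} for $F_A$, $J_\sigma$ and $\delta_n$. For $A\neq\emptyset$, choose a $2$-Lipschitz $s_{n,A}\in\mathcal F(K)$ with $|s_{n,A}(g)-\min_Ag|\leq\delta_n$ for all $g$. Define
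\[P_{\sigma,A}(f)=\chi\Big(\frac{s_{n,A}(f^\circ)-m_\sigma}{\delta_n}\Big)W_{\sigma,A}(f^\circ),\]
omitting the first factor if $A=\emptyset$. Then $P_{\sigma,A}\in\mathcal F(K)$ takes values in $[0,1]$, and:
\begin{itemize}
\item[(a)] if $P_{\sigma,A}(f)\neq0$, then $f^\circ>m_\sigma+\delta_n$ on $A$;
\item[(b)] if $f^\circ\geq l_{\sigma1}$ on $A$ and $f^\circ\leq r_{\sigma0}-w_\sigma$ on $F_A$, then $P_{\sigma,A}(f)=1$;
\item[(c)] if $f$ has a gap at $\sigma$ and $\max_{F_A}f^\circ\geq r_{\sigma0}$, then $P_{\sigma,A}(f)=0$.
\end{itemize}
There is $C_n\geq1$, depending only on $n$, such that
\[f\mapsto P_{\sigma,A}(f)\,\chi\Big(\frac{m_\sigma+f(\infty)-v(f)}{\delta_n}\Big)\]
is $C_n$-Lipschitz for every $2$-Lipschitz function $v$. Choose a decreasing sequence of positive numbers $\epsilon_n\leq\min\{\delta_n,2^{-n-2}\epsilon/C_n\}$. For each clopen $F$ with $\infty\notin F$ and each $r>0$, choose a $(1+\epsilon_n)$-Lipschitz $v_{n,F,r}\in\mathcal F(K)$ within $\epsilon_n$ of $M_{F,r}$.

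\smallskip
\noindent\emph{Step 2: a recursion of finite depth.}
Fix $N<\omega$. We define functions $u^N_{\sigma,F,r}$, for $n=|\sigma|\leq N$, clopen $F\subset K$ and $r\geq r_\sigma$, by downward recursion on $n$. They will satisfy
\begin{equation}\label{Eq:Estimates}
|u^N_{\sigma,F,r}-M_{F,r}|\leq\epsilon_n,\qquad\operatorname{Lip}(u^N_{\sigma,F,r})\leq1+2^{-n}\epsilon.
\end{equation}
For $n=N$ put $u^N_{\sigma,F,r}=M_{F,r}$. For $n<N$ put
\begin{align}
Q^N_{\sigma,A}(f)&=\chi\Big(\frac{m_\sigma+f(\infty)-u^N_{\sigma0,F_A,r_{\sigma0}}(f)}{\delta_n}\Big),\qquad T^N_{\sigma,A}=P_{\sigma,A}\,Q^N_{\sigma,A},\notag\\
u^N_{\sigma,F,r}&=\sum_AT^N_{\sigma,A}\,v_{n,F\cap V_A,r}+\Big(1-\sum_AT^N_{\sigma,A}\Big)u^N_{\sigma1,F,r}.\label{Eq:Recursion}
\end{align}
We check that the sums make sense and that \eqref{Eq:Estimates} is preserved. By \eqref{Eq:Estimates} at level $n+1$, the number $u^N_{\sigma0,F_A,r_{\sigma0}}(f)-f(\infty)$ is within $\delta_n$ of $\max\{r_{\sigma0},\max_{F_A}f^\circ\}$. Hence:
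\begin{itemize}
\item[(d)] if $Q^N_{\sigma,A}(f)\neq0$, then $f^\circ<m_\sigma-\delta_n$ on $F_A$;
\item[(e)] if $f^\circ\leq r_{\sigma0}$ on $F_A$, then $Q^N_{\sigma,A}(f)=1$.
\end{itemize}
Suppose that $T^N_{\sigma,A}$ is nonzero somewhere on the ball $B(f,\delta_n/2)$. By (a) and (d),
\[A\subset\{t\in K:f^\circ(t)\geq m_\sigma\}\subset V_A.\]
By Lemma \ref{Lem:Admissible}, this determines $A$ uniquely and independently of $N$. So on this ball the sums in \eqref{Eq:Recursion} reduce to one term, and the formula reads $Tv+(1-T)u'$, where $T=T^N_{\sigma,A}$, $v=v_{n,F\cap V_A,r}$ and $u'=u^N_{\sigma1,F,r}$.

Wherever $T\neq0$, condition (d) and the inequality $m_\sigma<r$ give $M_{F\cap V_A,r}=M_{F,r}$. This proves the first estimate in \eqref{Eq:Estimates}. It also shows that $|v-u'|\leq2\epsilon_n$ wherever $T\neq0$.

For the second estimate, take $g,h$ in the ball. If $T(g)=T(h)=0$, we use the estimate for $u'$. Otherwise we may assume that $T(g)\neq0$. The difference of the values of $Tv+(1-T)u'$ at $g$ and $h$ is
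\[T(h)\big(v(g)-v(h)\big)+\big(1-T(h)\big)\big(u'(g)-u'(h)\big)+\big(T(g)-T(h)\big)\big(v(g)-u'(g)\big).\]
Its absolute value is at most
\[(1+2^{-n-1}\epsilon+2\epsilon_nC_n)\|g-h\|\leq(1+2^{-n}\epsilon)\|g-h\|.\]
A uniform local Lipschitz bound on a Banach space is a global one, so \eqref{Eq:Estimates} holds.

\smallskip
\noindent\emph{Step 3: the recursion stabilizes locally.}
Fix $f\in C(K)$. Call $\sigma$ \emph{settled} if, for every clopen $F$ and every $r\geq r_\sigma$, there is a neighborhood of $f$ on which the functions $u^N_{\sigma,F,r}$, for all sufficiently large $N$, agree with one function of the form \eqref{Eq:Finite}. We make two observations.

\begin{itemize}
\item[(i)] \emph{If, for some $A$, we have $f^\circ>l_{\sigma1}$ on $A$ and $f^\circ<r_{\sigma0}-w_\sigma$ on $F_A$, then $\sigma$ is settled.}

These inequalities persist on a neighborhood of $f$. There (b) and (e) give $T^N_{\sigma,A}=1$, and so $u^N_{\sigma,F,r}=v_{n,F\cap V_A,r}$ for all $N>n$.

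\item[(ii)] \emph{If $\sigma1$ is settled, and either $\sigma0$ is settled or $f$ has a gap at $\sigma$, then $\sigma$ is settled.}

Only one set $A$ contributes to \eqref{Eq:Recursion} near $f$, so this is clear when $\sigma0$ is settled. If $f$ has a gap at $\sigma$, so does every $g$ near $f$. By (c) and (e), for such $g$ either $P_{\sigma,A}(g)=0$ or $Q^N_{\sigma,A}(g)=1$. Thus $T^N_{\sigma,A}=P_{\sigma,A}$ near $f$ for all $N>n$, and \eqref{Eq:Recursion} again gives the conclusion.
\end{itemize}

We claim that $\emptyset$ is settled. If it is not, then (ii) yields $\xi\in2^\omega$ such that no $\xi|n$ is settled, and such that $f$ has no gap at $\xi|n$ whenever $\xi(n)=0$. Let $c\in[1,2]$ be the common point of the intervals $I_{\xi|n}$.

Suppose first that $\xi$ is eventually zero. Then $w_{\xi|n}$ is eventually equal to some $w>0$, and the endpoints of $J_{\xi|n}$ tend to $c-w$ and $c$. For large $n$, the compact set $f^\circ[K]$ meets every closed subinterval of $J_{\xi|n}$ of length $\delta_n$. Hence it contains $[c-w,c]$. This is impossible, because $f^\circ[K]$ is countable.

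Suppose now that $\xi$ has infinitely many ones, so that $w_{\xi|n}\to0$. Let $A$ be the admissible set with $A\subset\{t:f^\circ(t)\geq c\}\subset V_A$. By compactness, $\max_{F_A}f^\circ<c$. Take $\sigma=\xi|n$ with $\xi(n)=1$ and $n$ so large that $r_{\sigma0}-w_\sigma>\max_{F_A}f^\circ$. Since $\xi$ has a further one after place $n$, we have $c>l_{\sigma1}$. By (i), $\sigma$ is settled, which is again a contradiction. This proves the claim.

Since $f$ was arbitrary, $u=\lim_Nu^N_{\emptyset,K,2}$ exists and belongs to $\mathcal F(K)$. By \eqref{Eq:Estimates}, $u$ is $(1+\epsilon)$-Lipschitz and $|u(f)-\max_Kf|\leq3$ for all $f$. The function $f\mapsto\frac{\epsilon}{3}u(3f/\epsilon)$ has the same Lipschitz constant and is within $\epsilon$ of $\max_Kf$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that some nonempty scattered compact space fails (A). Choose such a space $K$ of least density and, subject to this, of least height. Then $K$ is infinite. Partition $K$ into finitely many clopen sets, each containing exactly one point of maximal rank. One of these sets fails (A). Passing to a clopen subset does not increase the density, so we may assume that $K$ has a unique point $\infty$ of maximal rank. Clopen subsets not containing $\infty$ have smaller height. By minimality, the hypotheses of Theorem \ref{Thm:Step} hold, and this is a contradiction.

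Thus, for every nonempty scattered compact $K$, the norm $\|f\|=\max\{\max_Kf,\max_K(-f)\}$ is approximable. If $u$ is such an approximation with $\epsilon=1$, then $1-\chi\circ u$ is a Lipschitz member of $\mathcal F(K)$. It equals $1$ at the origin and vanishes when $\|f\|\geq4$.
\end{proof}

\section{Consequences for the geometry of $C(K)$ and $X$}\label{Sec-Geo}

Theorem \ref{main2} shows that, for spaces $C(K)$, the existence of a smooth bump does not depend on the order of smoothness and is separably determined.

\begin{corollary}\label{Cor:Equivalences}
For a compact space $K$ the following are equivalent.
\begin{itemize}
\item[(1)] $K$ is scattered.
\item[(2)] $C(K)$ has a Lipschitz $C^\infty$ bump which locally depends on finitely many coordinates.
\item[(3)] $C(K)$ admits $C^\infty$ partitions of unity.
\item[(4)] Every closed separable subspace of $C(K)$ has a Fr\'echet differentiable bump.
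\end{itemize}
\end{corollary}
\begin{proof}
Theorem \ref{main2} gives (1)$\Rightarrow$(2). By \cite[Theorem 1]{HH}, a space $C(K)$ with a $C^\infty$ bump admits $C^\infty$ partitions of unity, so (2)$\Rightarrow$(3). Partitions of unity provide a bump which is nonzero at the origin, and its restrictions give (4). Finally, (4) implies that $C(K)$ is an Asplund space, and hence that $K$ is scattered; see \cite{DGZ}.
\end{proof}

In particular, the function spaces on Kunen's compact space and on the compact space of \cite{BK} have $C^\infty$ bumps and $C^\infty$ partitions of unity, although they have no equivalent Fr\'echet smooth norm \cite{JM}, \cite{BK}.

Taken together, the two main theorems also separate the spaces $C(K)$ from the other isometric preduals of the spaces $\ell_1(I)$.

\begin{corollary}
The Asplund $L_1$-predual $X$ of Theorem \ref{main1} is not isomorphic to a subspace of $C(K)$ for any scattered compact space $K$.
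\end{corollary}
\begin{proof}
By Theorem \ref{main2}, every space isomorphic to such a subspace has a $C^\infty$ bump. By Theorem \ref{main1}, $X$ has none.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} C. Brech and P. Koszmider, \emph{Thin-very tall compact scattered spaces which are hereditarily separable}, Trans. Amer. Math. Soc. \textbf{363} (2011), 501--519.

\bibitem{Can} L. Candido, \emph{Few operators on Banach spaces $C_0(L\times L)$}, arXiv preprint, September 2024.

\bibitem{CK} L. Candido and P. Koszmider, \emph{On complemented copies of $c_0(\omega_1)$ in $C(K^n)$ spaces}, Studia Math. \textbf{233} (2016), 209--226.

\bibitem{DGZ} R. Deville, G. Godefroy and V. Zizler, \emph{Smoothness and renormings in Banach spaces}, Longman, Harlow, 1993.

\bibitem{Haj95} P. H\'ajek, \emph{Smooth norms that depend locally on finitely many coordinates}, Proc. Amer. Math. Soc. \textbf{123} (1995), 3817--3821.

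\bibitem{Haj98} P. H\'ajek, \emph{Smooth functions on $c_0$}, Israel J. Math. \textbf{104} (1998), 17--27.

\bibitem{HH} P. H\'ajek and R. Haydon, \emph{Smooth norms and approximation in Banach spaces of the type $C(K)$}, Q. J. Math. \textbf{58} (2007), 221--228. Numbering as in arXiv:math/0610421.

\bibitem{Hay90} R. Haydon, \emph{A counterexample to several questions about scattered compact spaces}, Bull. London Math. Soc. \textbf{22} (1990), 261--268.

\bibitem{Hay96} R. Haydon, \emph{Smooth functions and partitions of unity on certain Banach spaces}, Quart. J. Math. Oxford \textbf{47} (1996), 455--468.

\bibitem{Hay99} R. Haydon, \emph{Trees in renorming theory}, Proc. London Math. Soc. \textbf{78} (1999), 541--584.

\bibitem{JM} M. Jim\'enez Sevilla and J. P. Moreno, \emph{Renorming Banach spaces with the Mazur intersection property}, J. Funct. Anal. \textbf{144} (1997), 486--504.

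\bibitem{KZ} P. Koszmider and P. Zieli\'nski, \emph{Complementation and decompositions in some weakly Lindel\"of Banach spaces}, J. Math. Anal. Appl. \textbf{376} (2011), 329--341.

\bibitem{LL} A. J. Lazar and J. Lindenstrauss, \emph{On Banach spaces whose duals are $L_1$ spaces}, Israel J. Math. \textbf{4} (1966), 205--207.

\bibitem{Se} Z. Semadeni, \emph{Banach spaces of continuous functions}, Vol. I, PWN, Warsaw, 1971.

\bibitem{Smith} R. J. Smith, \emph{Tree duplicates, $G_\delta$-diagonals and Gruenhage spaces}, arXiv:1102.0982.

\bibitem{Tal} M. Talagrand, \emph{Renormages de quelques $C(K)$}, Israel J. Math. \textbf{54} (1986), 327--334.

\bibitem{Wells} J. Wells, \emph{Differentiable functions on $c_0$}, Bull. Amer. Math. Soc. \textbf{75} (1969), 117--118.

\end{thebibliography}

\end{document}
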